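# Packing spread sets by online sprinkling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a packing version of the fractional Kahn–Kalai theorem. It determines, up to a polylogarithmic factor, the density at which a random graph or hypergraph can be almost decomposed into tight Hamilton cycles, Hamilton ℓ-cycles, powers of Hamilton cycles, or arbitrary graphs of given bounded degree. It also gives a Pippenger-type matching theorem with no restriction on the uniformity, and the asymptotically sharp base in the sunflower problem with many petals.

## 1. Results

Hypergraphs $H_1,\dots,H_N$ *pack* into $G$ if $G$ contains edge-disjoint copies of them. We ask how small $p$ can be if given spanning hypergraphs are to pack into the random $h$-uniform hypergraph $G^{(h)}(n,p)$ and use almost all of its edges.

Frieze and Krivelevich [FK] began the study of this question for Hamilton $\ell$-cycles, in which consecutive edges share $\ell$ vertices. Their results, and those of Frieze, Krivelevich and Loh [FKL] and Bal and Frieze [BF], need densities polynomially larger than $n^{\ell-h}$, the natural lower bound.

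Ferber and Vu [FV] introduced *online sprinkling* and answered the question for perfect matchings up to a polylogarithmic factor. Their method was extended to loose cycles [FLMN], oriented cycles [FL] and trees [FS]. To my knowledge, every case $\ell\ge2$ remained open, as did the case of general bounded-degree graphs.

**Theorem 1.** For $h\ge2$ and $0<\varepsilon<1$ there is $C$ such that the following holds. Let $d\ge1/(h-1)$. Let $H_1,\dots,H_N$ be $h$-uniform hypergraphs with at most $n$ vertices and maximum degree at most $\Delta$. Suppose that every connected subgraph $F$ of any $H_i$ with $e(F)\ge1$ satisfies $e(F)-1\le d\,(v(F)-h)$. If
$$C(\Delta/n)^{1/d}\log^6n\le p\le1\qquad\text{and}\qquad\sum_ie(H_i)\le(1-\varepsilon)p\binom nh,$$
then $H_1,\dots,H_N$ pack into $G^{(h)}(n,p)$ with probability $1-o(1)$.

The table lists some special cases and the best earlier bounds known to me.

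| Objects packed | Density in Theorem 1 | Earlier |
|---|---|---|
| Hamilton $\ell$-cycles, $2\le\ell<h$ | $n^{\ell-h}\log^6n$ | polynomially larger; $n^{-1/16+o(1)}$ for $h=3$ [FKL] |
| $r$-th powers of Hamilton cycles, $r\ge2$ | $n^{-1/r}\log^6n$ | constant $p$ [KKOT] |
| Graphs of fixed maximum degree $\Delta$ | $n^{-2/(\Delta+2)}\log^6n$ | constant $p$ [KKOT] |
| Spanning trees of maximum degree $\Delta$ | $\Delta\log^6n/n$ | $\Delta^6\log^{36}n/n$, or $\Delta^2\log^{12}n/n$ if $p\le n^{-2/3}$ [FS] |

Every row is optimal up to the logarithmic factor. For constant $p$, [ABHP] allows trees of the slightly larger degree $cn/\log n$.

Theorem 1 follows from an abstract result. Let $X$ be a finite set, and let $X_p$ contain each element independently with probability $p$.

- A random set $A\subseteq X$ is *$q$-spread* if $\mathbb P(S\subseteq A)\le q^{|S|}$ for all $S$.
- It is *$(b,q)$-spread* if $b\le q$ and $\mathbb P(S\subseteq A)\le bq^{|S|-1}$ for all nonempty $S$.
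- A *packing* of random sets $A_1,\dots,A_N$ is a sequence of pairwise disjoint sets $S_i$ with $\mathbb P(A_i=S_i)>0$.

**Theorem 2.** There is an absolute constant $C$ such that the following holds. Let $|X|=M\ge2$ and $0<\varepsilon\le1$. For $i\le N$, let $A_i$ be a nonempty $(b_i,q)$-spread random set. If
$$(1+\varepsilon)\sum_ib_i+C\varepsilon^{-3}q\log^6M\le p\le1,$$
then $X_p$ contains a packing of $A_1,\dots,A_N$ with probability at least $1-1/M$.

Applying the theorem of Frankston, Kahn, Narayanan and Park [FKNP] repeatedly costs density $O(q\log M)$ per set. In Theorem 2 a polylogarithmic multiple of $q$ is paid once, and each set then costs only $(1+\varepsilon)b_i$.

For example, take a $D$-regular $k$-uniform hypergraph on $M$ vertices, with $k\ge2$, in which any $j$ vertices lie in at most $Dq^{j-1}$ edges. A uniformly random edge is $(k/M,2q)$-spread. So if $q=o(\log^{-6}M)$, there is an almost perfect matching, *however large $k$ is*. By comparison, the large-uniformity nibble theorem of [ABKV] uses only pair codegrees but needs them to be exponentially small in $k$ relative to $D$.

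For ordinary spread we prove a bound that does not depend on $|X|$.

**Theorem 3.** There is an absolute constant $C$ such that the following holds. Let $A_1,\dots,A_N$ be $q$-spread random sets of size at most $k$, where $k\ge1$, with $\sum_i\mathbb P(x\in A_i)\le\beta$ for all $x$. Let $0<\varepsilon\le1$ and $0<\delta\le1/2$. If
$$(1+\varepsilon)\beta+C\varepsilon^{-1}q\sqrt N\log(Nk/\delta)\le p\le1,$$
then $X_p$ contains a packing of $A_1,\dots,A_N$ with probability at least $1-\delta$.

Let $f(k,r)$ be the largest size of a family of $k$-sets with no $r$-sunflower, that is, no $r$ members whose pairwise intersections all coincide.

**Corollary 4.** For $k,r\ge2$ and $0<\varepsilon\le1$,
$$f(k,r)\le\big((1+\varepsilon)r+C\varepsilon^{-1}\sqrt r\log(2rk)\big)^k.$$
Since $f(k,r)\ge(r-1)^k$, it follows that $f(k,r)^{1/k}=(1+o(1))r$ whenever $r/\log^2k\to\infty$.

This asymptotic was known for fixed $k$ [KRT], while [ALWZ, BCW] give $f(k,r)\le(Cr\log k)^k$. A recent preprint [O], which I have not been able to consult, announces an exponential bound for sunflowers. I therefore claim no priority for bounds of the form $(Cr)^k$. The point of Corollary 4 is the leading constant 1.

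**Method.** As in [FV], we generate the random set while building the packing, and we bound the total weight sprinkled on each element. A general spread measure comes with no greedy embedding algorithm. We instead keep a random pool and take from it the *first* available set in a suitable order. Sprinkling then repairs the pool exactly, at an expected cost essentially equal to the marginals of the set removed. Global hypercontractivity shows that this cost does not accumulate on a few elements.

**Notation.** We allow $p=(p_x)$ to be a vector in $X_p$. In a union such as $U\cup X_p$, the two sets are independent. For random sets $S,T$, let $\operatorname{err}(S,T)$ be the minimum of $\mathbb P(S\not\subseteq T)$ over all couplings. By gluing couplings, $\operatorname{err}$ satisfies the triangle inequality. It does not increase when an independent random set is added to both arguments.

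## 2. Selecting a set and repairing the pool

The first lemma is a form of the resampling argument of [ALWZ, FKNP], following the Bayesian approach of [MNSZ].

**Lemma 5.** Let $B$ be $q$-spread and let $w\in(0,1]^X$. One can couple $B$ with $W\sim X_w$ so that $B\setminus W$ is $q$-spread conditionally on $W$, and
$$\mathbb E|B\setminus W|\le eq\sum_x\mathbb P(x\in B)/w_x.$$

*Proof.* Let $\mu$ be the law of $B$, and write $w^S=\prod_{x\in S}w_x$. Take $G\sim\mu$ independent of $W$. Put $Z=G\cup W$ and $L(z)=\sum_{S\subseteq z}\mu(S)/w^S$, so that $\mathbb P(Z=z)=\mathbb P(W=z)L(z)$.

Given $(G,W)$, draw $B$ from the conditional law of $G$ given $Z$. Then $B\sim\mu$ and $B\setminus W\subseteq G\cap B$. Since $G$ is independent of $W$, the first assertion follows.

For $S,T\subseteq z$ with $L(z)>0$,
$$\mathbb P(G=S,B=T,Z=z)=\frac{\mu(S)\mu(T)\mathbb P(W=z)}{w^Sw^TL(z)}.$$
Set $g(S,T)=e^{|S\cap T|}\prod_{x\in T}(1+eq/w_x)^{-1}$. Summing over $z$ gives
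$$\mathbb E[L(Z)g(G,B)]=\sum_{S,T}\mu(S)\mu(T)g(S,T)/w^{S\cap T}\le1,$$
because
$$\sum_S\mu(S)\frac{e^{|S\cap T|}}{w^{S\cap T}}\le\sum_{R\subseteq T}\frac{(eq)^{|R|}}{w^R}=\prod_{x\in T}(1+eq/w_x).$$
Also $\mathbb E[1/L(Z)]\le1$. Two applications of Jensen's inequality give $\mathbb E\log g(G,B)\le-\mathbb E\log L(Z)\le0$. The second assertion follows from $\log(1+y)\le y$. ∎

The lemma can be iterated. Condition on the sets $W$ drawn so far, and apply it to the part of $B$ not yet covered. The successive sets $W$ are then independent.

A *selector* for a law $\mu$ is a linear order on $\operatorname{supp}\mu\cup\{\bot\}$, where the failure symbol $\bot$ is treated as an extra copy of the empty set. We write $\varphi(V)$ for the first option contained in $V$. Thus
$$\varphi(V)\subseteq V'\subseteq V\quad\Longrightarrow\quad\varphi(V')=\varphi(V).\tag{1}$$

**Lemma 6.** Let $\mu$ be $q$-spread, let $t$ be a positive integer, and suppose $\sigma=6tq\le1$. There is a random selector $\varphi$, independent of $V\sim X_\sigma$, such that
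$$\mathbb P(\varphi(V)=S)\le\mu(S)\ \text{ for all }S\in\operatorname{supp}\mu,\qquad\mathbb P(\varphi(V)=\bot)\le2^{-t}|X|.$$

*Proof.* Apply Lemma 5 $t$ times with $w=6q$. This couples $A\sim\mu$ with $V$ so that $\mathbb P(A\not\subseteq V)\le2^{-t}|X|$.

Give the options arbitrary nonnegative prices $c$, and order them by price. This selector never pays more than the choice "$A$ if $A\subseteq V$, otherwise $\bot$". Its expected price is therefore at most $\sum_Sc(S)\mu(S)+c(\bot)2^{-t}|X|$. By the minimax theorem, some mixture of selectors satisfies all the required inequalities at once. ∎

Call $x$ *pivotal* if $x\in\varphi(V\cup\{x\})$. This event depends only on $\varphi$ and $V\setminus\{x\}$.

**Lemma 7 (repair).** In Lemma 6, suppose that $\mu$ is $(b,q)$-spread and $\sigma\le1/2$. Put $A=\varphi(V)$. There are functions $\lambda_x(\varphi,V)\in[0,1]$ with the following properties.

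(a) The functions $f_x(V)=\mathbb P_\varphi(x\text{ is pivotal})$ and $g_x(V)=\mathbb E_\varphi\lambda_x(\varphi,V)$ satisfy, for all $S\subseteq X$,
$$\mathbb Ef_x(V\cup S)\le2^{|S|}b/\sigma,\qquad\mathbb Eg_x(V\cup S)\le3^{|S|}b/\sigma.$$

(b) Given $(\varphi,V)$, let $Y$ contain each $x$ independently with probability $1-e^{-z_x}$, where
$$z_x=\log\Big(1+\frac{\sigma\lambda_x}{1-\sigma}\Big).$$
Then $(V\setminus A)\cup Y$ has law $X_\sigma$ and is independent of $(\varphi,A)$.

*Proof.* A pivotal element never lies in $V\setminus A$. If $x$ is not pivotal, then by (1) the output does not depend on whether $x\in V$. Hence
$$\mathbb P(x\in V\setminus A\mid\varphi,A,V\setminus\{x\})=\sigma\,\mathbf 1[x\text{ is not pivotal}].\tag{2}$$
Order $X$. Let $\mathcal G_x$ be generated by $\varphi$, $A$ and $\{y\in V:y<x\}$. Define $\lambda_x=\mathbb P(x\text{ is pivotal}\mid\mathcal G_x)$.

For (b), condition on $(\varphi,A)$ and expose $V$ and $Y$ element by element. By (2), the conditional probability that $x\notin(V\setminus A)\cup Y$ is always $(1-\sigma+\sigma\lambda_x)e^{-z_x}=1-\sigma$. This proves (b).

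For the first bound in (a) we may assume $x\notin S$. By (2), $V\setminus A$ is $\sigma$-spread given $(\varphi,A)$. Therefore
$$\sigma^{|S|+1}\mathbb Ef_x(V\cup S)=\mathbb P(x\in A,\ S\subseteq V)\le\sum_{T\subseteq S}bq^{|T|}\sigma^{|S\setminus T|}\le b(2\sigma)^{|S|}.$$

For the second, let $Z=A\cup\{y\in V:y<x\}$. This set is $\mathcal G_x$-measurable, and $V\setminus Z$ is $\sigma$-spread given $\mathcal G_x$, again by (2). So
$$\sigma^{|S|}\mathbb Eg_x(V\cup S)=\mathbb E\big[\lambda_x\mathbf 1[S\subseteq V]\big]\le\sum_{T\subseteq S}\sigma^{|S\setminus T|}\,\mathbb P(x\text{ is pivotal},\ T\subseteq Z).$$
Since $Z\subseteq V$, the first bound shows that the last probability is at most $(2\sigma)^{|T|}b/\sigma$. Summing over $T$ finishes the proof. ∎

## 3. Averaging over a larger pool

The next lemma uses the replacement proof of global hypercontractivity from [KLLM], and a level-$d$ argument in the spirit of [KLM].

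**Lemma 8.** Let $t\ge4$ be even, $0<\eta\le1$, $\alpha\ge e^{-t}$ and $0<\rho\le(\eta/(32t^2))^2$. Let $W\sim X_s$, and let $V$ keep each element of $W$ independently with probability $\rho$. Suppose $f:2^X\to[0,1]$ satisfies $\mathbb Ef(V\cup S)\le3^{|S|}\alpha$ for all $S$. Then, for $y\ge1$,
$$\mathbb P\big(\mathbb E[f(V)\mid W]>(1+y\eta)\alpha\big)\le(2y)^{-t}.$$

*Proof.* **A moment bound.** Let $g$ be a homogeneous multilinear polynomial of degree $j$ in independent centred variables $\xi_x$, each with $|\xi_x|\le1$ and variance $v$. Write $\partial_T$ for differentiation in the variables indexed by $T$. We claim that
$$\|g\|_t\le(2t)^j\max_T\|\partial_Tg\|_2.\tag{3}$$
Let $\zeta_x$ be independent uniform signs. For real $a,c$, the binomial theorem gives
$$\mathbb E(a+c\xi_x/t)^t\le a^t+v(a^{t-2}c^2+c^t)\le\mathbb E(a+2c\sqrt v\,\zeta_x/t)^t+vc^t.$$
Apply this in each coordinate in turn. Then apply Bonami's $(2,t)$-hypercontractive inequality for uniform signs, which is valid because $2/t\le(t-1)^{-1/2}$. We obtain
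$$t^{-jt}\mathbb Eg^t\le\sum_Tv^{|T|}\,\mathbb E\big[(\partial_Tg)(2\sqrt v\,\zeta/t)^t\big]\le\sum_Tv^{|T|}\|\partial_Tg\|_2^t.$$
Orthogonality gives $\sum_Tv^{|T|}\|\partial_Tg\|_2^2=2^j\|g\|_2^2$, and (3) follows.

**The homogeneous parts of $f$.** Put $\sigma=\rho s\le1/2$. Expand $f$ in the variables $\mathbf 1[x\in V]-\sigma$, and let $f_j$ be its part of degree $j$.

The derivative $\partial_Tf$ is a signed sum of the functions $f((V\setminus T)\cup T')$ over $T'\subseteq T$. Such a function has mean at most $2^{|T\setminus T'|}3^{|T'|}\alpha$. Thus $\|\partial_Tf\|_1\le5^{|T|}\alpha$ and $\|\partial_Tf\|_\infty\le2^{|T|}$. Since $\alpha^{-1/t}\le e$, interpolation gives
$$\|\partial_Tf\|_{t/(t-1)}\le e\alpha5^{|T|}.$$
Let $m_j=\max_T\|\partial_Tf_j\|_2$, attained at a set $T$ with $|T|\le j$. By orthogonality, Hölder's inequality and (3),
$$m_j^2=\mathbb E[\partial_Tf\cdot\partial_Tf_j]\le e\alpha5^{|T|}(2t)^{j-|T|}m_j.$$
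Hence $m_j\le e\alpha(2t)^j$.

**Conclusion.** The function $F=\mathbb E[f(V)\mid W]$ is obtained by replacing each variable by $\rho(\mathbf 1[x\in W]-s)$. Since $s(1-s)\le\sigma(1-\sigma)/\rho$, its part $F_j$ of degree $j$ satisfies $\|\partial_TF_j\|_2\le\rho^{j/2}m_j$ for all $T$. By (3),
$$\|F-\mathbb EF\|_t\le e\alpha\sum_{j\ge1}(4t^2\sqrt\rho)^j\le\eta\alpha/2.$$
As $\mathbb EF\le\alpha$, Markov's inequality completes the proof. ∎

## 4. Proof of Theorem 2

The sets $A_i$ are nonempty, so $b_i\ge1/M$ and $N\le M$. Let $\mu_i$ be the law of $A_i$. Let $t$ be the least even integer with $2^t\ge9M^4$, and set
$$\eta=\frac\varepsilon{10},\quad\rho_0=\Big(\frac\eta{32t^2}\Big)^2,\quad\sigma_0=6tq,\quad q_1=\frac{4\sigma_0}\eta,\quad\sigma=6tq_1,\quad s=\frac\sigma{\rho_0}.$$
Then $s=O(\varepsilon^{-3}q\log^6M)$. Define
$$u_n=3s+(1+\eta)^4\sum_{i\le n}b_i,\qquad b_i'=\frac{(1+\eta)b_i}{1-u_{i-1}}.$$
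We have $(1+\eta)^4\le(1-\eta)(1+\varepsilon)$, so $u_N\le(1-\eta)p$ if $C$ is large. In particular $s\le1/3$, $\sigma_0/\eta\le\sigma\le\rho_0$ and $b_i'\le q_1$.

### Step 1: avoiding a random set

**Claim.** For each $i$ and each $Q\subseteq X$ there is a $(b_i',q_1)$-spread law $\mu_i^Q$, supported on $\emptyset$ and the members of $\operatorname{supp}\mu_i$ disjoint from $Q$. These laws can be chosen so that $\mathbb E\mu_i^Q(\emptyset)\le4M2^{-t}$ when $Q\sim X_{u_{i-1}}$.

*Proof.* Let $Q\sim X_{u_{i-1}}$. Let $V$ keep each element of $X\setminus Q$ independently with probability $\rho=\sigma_0/(1-u_{i-1})\le\rho_0$. Then $V\sim X_{\sigma_0}$. Take $\varphi$ and $f_x$ from Lemmas 6 and 7 for $\mu_i$.

Call $Q$ *good* if, for all $S$ and all $x\notin S$,
$$\mathbb E[f_x(V\cup S)\mid Q]\le(1+\eta)4^{|S|}b_i/\sigma_0.$$
Apply Lemma 8 to $f_x(\,\cdot\cup S)$ with $W=X\setminus Q$, $\alpha=2^{|S|}b_i/\sigma_0$ and $y=2^{|S|}$. It shows that $Q$ fails to be good with probability at most $M\sum_S2^{-t(|S|+1)}\le3M2^{-t}$.

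For good $Q$, let $\mu_i^Q$ be the conditional law of $\varphi(V)$, reading $\bot$ as $\emptyset$. For $x\notin S$,
$$\mathbb P(S\cup\{x\}\subseteq\varphi(V)\mid Q)\le\rho^{|S|+1}\mathbb E[f_x(V\cup S)\mid Q]\le b_i'(4\rho)^{|S|}\le b_i'q_1^{|S|}.$$
For other $Q$, let $\mu_i^Q$ be the point mass at $\emptyset$. Adding the failure probability in Lemma 6 proves the claim. ∎

### Step 2: the process

Give each $x$ an independent rate-one Poisson process on $[0,\infty)$. To *sprinkle weight $z$ on $x$* is to inspect the next unused interval of length $z$, and to accept $x$ if that interval contains a point. Given the past, this succeeds with probability $1-e^{-z}$, independently for different $x$.

Create a pool $W_0\sim X_s$ by sprinkling weight $-\log(1-s)\le2s$ on every element. Write $U_n=S_1\cup\dots\cup S_n$, where $S_i$ is the output of round $i$. That round runs as follows.

1. Using only $U_{i-1}$ and fresh randomness, draw $Q_i\sim X_{u_{i-1}}$ so that
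$$\mathbb P(U_{i-1}\not\subseteq Q_i)=\operatorname{err}(U_{i-1},X_{u_{i-1}}).$$
2. Define $s^\circ$ by $(1-\sigma)(1-s^\circ)=1-s$. Draw $(V_i,V_i^\circ)$ from the law of an independent pair $(X_\sigma,X_{s^\circ})$ conditioned to have union $W_{i-1}$.
3. Draw the selector $\varphi_i$ of Lemma 6 for $\mu_i^{Q_i}$, and put $S_i=\varphi_i(V_i)$.
4. Sprinkle the weights $z_x$ of Lemma 7(b), obtaining a set $Y_i$. Put $W_i=(V_i\setminus S_i)\cup Y_i\cup V_i^\circ$.

By induction, $W_i$ has law $X_s$ and is independent of $(Q_1,S_1,\dots,Q_i,S_i)$. Indeed, given $(Q_1,S_1,\dots,S_{i-1},Q_i)$, the sets $V_i$ and $V_i^\circ$ are independent with laws $X_\sigma$ and $X_{s^\circ}$, so Lemma 7(b) applies.

The pool may contain previously used elements. Disjointness comes instead from $S_i\cap Q_i=\emptyset$. Every element of every pool, and hence of $U_n$, was accepted in some sprinkling.

### Step 3: the accumulated weight

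Fix $x$ and $n$. Let $\lambda^i$ be the value of $\lambda_x$ in round $i$. Let $\bar\lambda^i$ be its conditional expectation given everything up to and including the choice of $Q_i$.

Given $W_{i-1}$, the set $V_i$ keeps each of its elements independently with probability $\rho_0$. Hence $\bar\lambda^i=\mathbb E[g_x(V_i)\mid W_{i-1},Q_i]$, where the function $g_x$ depends only on $i$ and $Q_i$. The pool $W_{i-1}$ is independent of $Q_i$. Lemmas 7(a) and 8, applied conditionally on $Q_i$, therefore give
$$\mathbb P\big(\bar\lambda^i>(1+\eta)b_i'/\sigma\big)\le2^{-t}.\tag{4}$$

Since $(1+\eta)^\lambda\le1+\eta\lambda$ on $[0,1]$, successive conditioning gives
$$\mathbb E\prod_{i\le n}(1+\eta)^{\lambda^i}e^{-\eta\bar\lambda^i}\le1.$$
So, with probability at least $1-e^{-t}$,
$$\sum_{i\le n}\lambda^i\le(1+\eta)\sum_{i\le n}\bar\lambda^i+2t/\eta.\tag{5}$$

Round $i$ sprinkles weight at most $(1+\eta)\sigma\lambda^i$ on $x$. By (4), (5) and a union bound, with probability at least $1-2M^22^{-t}$ the total weight on every element after round $n$ is at most
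$$3s+(1+\eta)^3\sum_{i\le n}b_i'=u_0+\sum_{i\le n}\frac{u_i-u_{i-1}}{1-u_{i-1}}\le-\log(1-u_n).$$
The elements whose first Poisson point is at most $-\log(1-u_n)$ form a copy of $X_{u_n}$. Hence
$$\operatorname{err}(U_n,X_{u_n})\le2M^22^{-t}\qquad\text{for all }n\le N.$$

If $U_{i-1}\subseteq Q_i$ and $S_i$ is nonempty for every $i$, then $S_1,\dots,S_N$ is a packing. Each $S_i$ is empty with probability at most $5M2^{-t}$, by the Claim and Lemma 6. Since $u_N\le p$, the probability that $X_p$ contains no packing is at most
$$\big(2(N+1)M^2+5NM\big)2^{-t}\le9M^32^{-t}\le1/M.\qquad∎$$

## 5. Proof of Theorem 1

Assume $n\ge2h$, and discard any $H_i$ with no edges. Let $H$ be one of the $H_i$, padded to $n$ vertices, and let $A$ be a uniformly random copy of it in $X=\binom{[n]}h$. Put
$$b=e(H)\Big/\binom nh,\qquad y=36h\Delta/n,\qquad q=y^{1/d}.$$
Then $q\le(36h)^{h-1}(\Delta/n)^{1/d}$, so the hypothesis on $p$ forces $y\le1$ when $C$ is large. Since $e(H)\le n\Delta/h$,
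$$b\le e(H)h!(6/n)^h\le y^{h-1}\le q.\tag{6}$$

Let $S\subseteq X$ be nonempty and span $v$ vertices. Suppose it has $c$ components, the $j$-th with $v_j$ vertices and $e_j$ edges. We may assume that $S$ embeds in $H$.

The $j$-th component has at most $e(H)h!(h\Delta)^{v_j-h}$ embeddings in $H$. To see this, embed one edge, and then repeatedly embed a neighbour of an embedded vertex. Also
$$n(n-1)\cdots(n-v+1)\ge h!\binom nh(n/6)^{v-h}.$$
Using (6) and $v_j-h\ge(e_j-1)/d$, we get
$$\mathbb P(S\subseteq A)\le b\,\big(e(H)h!(6/n)^h\big)^{c-1}\prod_jy^{v_j-h}\le bq^{|S|-1}.$$
Thus $A$ is $(b,q)$-spread. The corresponding numbers $b_i$ satisfy $(1+\varepsilon)\sum_i b_i\le(1-\varepsilon^2)p$, so Theorem 2 applies. ∎

**The rows of the table.** The following values of $d$ are admissible.

- In a subgraph of an $\ell$-cycle, either $v\ge h+(e-1)(h-\ell)$, or $v=n$ and $e\le n/(h-\ell)$. So $d=1/(h-\ell)+O(1/n)$ works.
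- A subgraph of the $r$-th power of a cycle is either $r$-degenerate, in which case $e-1\le r(v-2)$, or has $v\ge n/r$ and $e\le rv$. So $d=r+O(1/n)$ works.
- For graphs of maximum degree $\Delta$, the bound $e\le\min\{\binom v2,\Delta v/2\}$ gives $d=(\Delta+2)/2$.
- For trees, $d=1$.

The $O(1/n)$ terms change $n^{-1/d}$ by a factor $1+o(1)$.

For optimality in the first two rows, the first moment shows that even one copy needs $p=\Omega(n^{\ell-h})$ and $p=\Omega(n^{-1/r})$, respectively. In the third row, an almost decomposition into $K_{\Delta+1}$-factors needs $\Omega(n^2p)$ copies of $K_{\Delta+1}$, which forces $p=\Omega(n^{-2/(\Delta+2)})$ for $\Delta\ge2$. In the last row, $G(n,p)$ must be connected and have a vertex of degree at least $\Delta$, so $p=\Omega(\Delta/n)$.

## 6. Proof of Theorem 3 and Corollary 4

Lemma 8 is replaced here by averaging over several disjoint pools. We also refine the selectors so that the repair cost has exponential tails.

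### Selectors with levels

Put $\sigma=44q$, and let $J$ be a positive integer with $J\sigma\le1$. Let the *levels* $\tau_x$ be independent, equal to each of $1,\dots,J$ with probability $\sigma$, and equal to $\infty$ otherwise.

A *level rule* $\varphi$ for a random set $A$ is given by nonnegative prices $\alpha_x,\pi_x,\gamma$. It picks the cheapest of the following options, breaking ties by a fixed order:

- a set $S$ in the support of $A$ whose levels are all finite, at cost $\sum_{x\in S}(\alpha_x+\pi_x2^{\tau_x})$;
- the failure symbol $\bot$, at cost $\gamma$.

Raising the level of an element outside $\varphi(\tau)$ does not change the output. So there is a threshold $\theta_x\in\{0,\dots,J\}$, depending only on $\varphi$ and the other levels, such that $x\in\varphi(\tau)$ exactly when $\tau_x\le\theta_x$. All values $\tau_x>\theta_x$ give the same output.

The next lemma is related to Pham's sharp selector theorem [P].

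**Lemma 9.** Let $A$ be $q$-spread with $|A|\le k$, and put $b(x)=\mathbb P(x\in A)$. There is a random level rule, independent of $\tau$, such that for all $x$,
$$\sigma\,\mathbb E\theta_x\le b(x),\qquad\sigma\,\mathbb E(2^{\theta_x}-1)\le8b(x),\qquad\mathbb P(\varphi(\tau)=\bot)\le4^{1-J}k.$$

*Proof.* Ignore elements with $b(x)=0$. Fix prices, and order the elements by decreasing $\pi_x$. Let $a(x)=\sum_{y\preceq x}b(y)$, let $m(x)=\lceil\log_4a(x)\rceil$, and let $m^*=\max_xm(x)$.

Iterate Lemma 5 with sets $W_i$, for $i=m^*,m^*-1,\dots,\min_xm(x)-J+1$, where $W_i$ has density $22q\min\{1,2^{m(x)-i}\}$ at $x$. Put $B_i=A\setminus\bigcup_{i'>i}W_{i'}$. Then $\mathbb E|B_i|\le4^i$ by downward induction, since
$$\mathbb E|B_{i-1}|\le\frac e{22}\Big(4^i+\sum_{m<i}2^{i-m}4^m\Big)=\frac{2e}{22}\,4^i\le4^{i-1}.$$

For $1\le j\le J$, the element $x$ lies in $\bigcup_{i>m(x)-j}W_i$ with probability at most $22q(j+1)\le j\sigma$. So we can couple the independent levels with the $W_i$ in such a way that this event implies $\tau_x\le j$. Then, for every $x$ and every $0\le j\le J$,
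$$\sum_{y\preceq x}\mathbb P(y\in A,\ \tau_y>j)\le4^{m(x)-j}\le4^{1-j}a(x).$$
For $j\ge1$ this holds because every element counted lies in $B_{m(x)-j}$, and for $j=0$ it is trivial.

Taking $j=J$ shows that $A$ has an infinite level with probability at most $4^{1-J}k$. Summation by parts along the order gives
$$\mathbb E\sum_{x\in A,\ \tau_x\le J}\pi_x2^{\tau_x}\le\sum_{j\ge1}2^j4^{2-j}\sum_x\pi_xb(x)=16\sum_x\pi_xb(x).$$
The level rule with these prices therefore has expected cost at most $\sum_x(\alpha_x+16\pi_x)b(x)+\gamma4^{1-J}k$.

By the minimax theorem, some mixture of level rules has the required failure probability and satisfies, for all $x$,
$$\mathbb P(x\in\varphi(\tau))\le b(x),\qquad\mathbb E\big[2^{\tau_x}\mathbf 1[x\in\varphi(\tau)]\big]\le16b(x).$$
The two left sides equal $\sigma\mathbb E\theta_x$ and $2\sigma\mathbb E(2^{\theta_x}-1)$. ∎

### Disjoint pools

Suppose $LJ\sigma\le1$. Let each $x$ independently receive at most one label $(i,j)\in[L]\times[J]$, each with probability $\sigma$. Put $\tau^i_x=j$ if $x$ has label $(i,j)$, and $\tau^i_x=\infty$ if its label has no such form. The following is an analogue of an inequality of Carlen, Lieb and Loss [CLL].

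**Lemma 10.** For nonnegative functions $f_i$, we have $\mathbb E\prod_if_i(\tau^i)\le\prod_i\big(\mathbb Ef_i(\tau^i)^2\big)^{1/2}$.

*Proof.* Integrating out one element at a time reduces the claim to $|X|=1$. By scaling and continuity, assume $f_i(\infty)=1$. Let $v_i$ be the mean of $f_i$ over the finite levels, let $\bar v$ be the mean of the $v_i$, and let $a=J\sigma$. The left side equals $1+La(\bar v-1)$.

Put $\Phi(a,v)=1+a(v^2-1)$, so that $\mathbb Ef_i^2\ge\Phi(a,v_i)$. For positive $a,a'$ with $a+a'\le1$,
$$\Phi(a,v)\Phi(a',v')-\Phi\Big(a+a',\frac{av+a'v'}{a+a'}\Big)=aa'\Big[\frac{(v-v')^2}{a+a'}+(v^2-1)(v'^2-1)\Big].$$
The bracket is at least $(vv'-1)^2\ge0$. Hence $\prod_i\Phi(a,v_i)\ge\Phi(La,\bar v)\ge(1+La(\bar v-1))^2$. ∎

### Proof of Theorem 3

We may assume $\beta\le Nq$. Raising $\varepsilon$ to $N^{-1/2}$ adds at most $q\sqrt N$ to the first term, so we may also assume $\varepsilon\ge N^{-1/2}$. Set
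$$\eta=\frac\varepsilon3,\quad\nu=\frac\eta{34},\quad L=\lceil\sqrt N\rceil,\quad J=\Big\lceil\log_4\frac{8Nk}\delta\Big\rceil,\quad\Lambda=\log\frac{36N^2k}\delta,\quad s=\frac{LJ\sigma}\eta.$$
Split the indices into at most $L$ batches of size at most $L$. For a batch $I$, put
$$\beta_x=\sum_{i\in I}\mathbb P(x\in A_i),\qquad c_x=(1+\eta)\beta_x+\sigma\Lambda/\nu.$$

We maintain the union $U$ of the sets chosen so far and a deterministic vector $u$. Initially $U=\emptyset$ and $u_x=s$. Each batch adds $c_x$ to $u_x$. If $C$ is large, then throughout
$$u_x\le s+(1+\eta)\beta+L\sigma\Lambda/\nu\le(1-\eta)p.$$
We will bound $\operatorname{err}(U\cup X_s,X_u)$, which is initially zero.

**Choosing a batch.** Couple $Q\sim X_u$ with $U$ so that $\mathbb P(U\not\subseteq Q)=\operatorname{err}(U,X_u)$. Put
$$\sigma_x=\frac\sigma{1-u_x},\qquad c_x'=\frac{c_x}{1-u_x}.$$
Given $(U,Q)$, label the elements independently as follows.

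- Every $x$ is labelled *out* with probability $(1-s)(1-c_x')$.
- If $x\notin Q$, it receives each label $(i,j)\in I\times[J]$ with probability $\sigma_x$.
- In all remaining cases it is labelled *spare*.

This is possible because $LJ\sigma_x\le s$. The set $R$ of elements not labelled *out* has law $X_s\cup X_{c'}$ and is independent of $U$.

Without conditioning on $Q$, the labels $(i,j)$ have exactly the law in Lemma 10. Take independent rules $\varphi_i$ from Lemma 9, with thresholds $\theta^i_x$, and put $S_i=\varphi_i(\tau^i)$. These sets are pairwise disjoint, and their union $Y$ lies in $R\setminus Q$.

**The cost is concentrated.** Let $\Theta_x=\sum_{i\in I}\theta^i_x$. For $0\le y\le\log2$ and $\theta\ge0$, comparing power series gives
$$e^{y\theta}\le1+y\theta+(y/\log2)^2(2^\theta-1).$$
So Lemma 9 gives $\mathbb Ee^{y\theta^i_x}\le\exp\big((y+17y^2)\mathbb P(x\in A_i)/\sigma\big)$.

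Apply Lemma 10 conditionally on the rules, and then Jensen's inequality. With $y=2\nu$ this yields
$$\mathbb Ee^{\nu\Theta_x}\le\exp\big((1+\eta)\nu\beta_x/\sigma\big).$$
Moreover $(\sigma\Theta_x-c_x)_+\le(\sigma/\nu)e^{-\nu c_x/\sigma}(e^{\nu\Theta_x}-1)$. Using $e^m-1\le me^m$, we obtain
$$\mathbb E(\sigma\Theta_x-c_x)_+\le2\beta_xe^{-\Lambda}.\tag{7}$$

**Recovering the pool.** Let $\mathcal G$ consist of $U$, $Q$, the rules and their outputs. Let $r_x$ be the probability that $x\in R$, given $\mathcal G$ and the labels of all other elements.

If $x\in Q\cup Y$, then $r_x\ge s$. Otherwise, the conditioning excludes exactly the labels $(i,j)$ with $j\le\theta^i_x$, so
$$1-r_x=\frac{(1-s)(1-c_x')}{1-\sigma_x\Theta_x}.$$
Since $\sigma_x\Theta_x\le s$ and $1-u_x\ge\eta$, in all cases
$$(s-r_x)_+\le\eta^{-1}(\sigma\Theta_x-c_x)_+.\tag{8}$$

Given $\mathcal G$, generate $R$ element by element using independent uniform variables $\omega_x\in[0,1]$. Put $x$ in $R$ when $\omega_x$ is at most its conditional probability $\bar r_x$ given the earlier decisions. The set $V=\{x:\omega_x\le s\}$ has law $X_s$ and is independent of $\mathcal G$.

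Each $\bar r_x$ is a conditional expectation of $r_x$. So Jensen's inequality, (7) and (8) give
$$\mathbb P(V\not\subseteq R)\le\sum_x\mathbb E(s-r_x)_+\le2\eta^{-1}|I|ke^{-\Lambda}.$$
Since $Y\subseteq R$, this quantity bounds $\operatorname{err}(U\cup Y\cup X_s,\ U\cup X_s\cup X_{c'})$. Also $X_u\cup X_{c'}$ has law $X_{u+c}$. Therefore
$$\operatorname{err}(U\cup Y\cup X_s,X_{u+c})\le\operatorname{err}(U\cup X_s,X_u)+2\eta^{-1}|I|ke^{-\Lambda}.$$

**Conclusion.** The error never exceeds $\delta_0=2\eta^{-1}Nke^{-\Lambda}$. The construction fails only if $U\not\subseteq Q$ in some batch, some rule returns $\bot$, or the final union is not contained in the coupled copy of $X_p$. The total probability is at most $(L+1)\delta_0+4^{1-J}Nk\le\delta$. ∎

### Proof of Corollary 4

Let $\kappa=(1+\varepsilon)r+C\varepsilon^{-1}\sqrt r\log(2rk)$, and let $\mathcal F$ be a family of more than $\kappa^k$ sets of size $k$. Choose a maximal set $K$ that lies in at least $\kappa^{-|K|}|\mathcal F|$ members. Then $|K|<k$.

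If $F$ is a uniformly random member containing $K$, then $F\setminus K$ is $(1/\kappa)$-spread, by the maximality of $K$. Apply Theorem 3 with $N=r$, $\beta=r/\kappa$, $\delta=1/2$ and $p=1$. It gives $r$ pairwise disjoint nonempty sets of the form $F\setminus K$. The corresponding members form a sunflower. ∎
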